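# Diophantine stability in solvable extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be any abelian variety over any number field $k$. We prove that for every nontrivial finite group $G$ of odd order there are infinitely many $G$-extensions $L/k$ with $A(L)=A(k)$. The same holds for every curve of positive genus. For an arbitrary solvable group $G$, the new points can be confined to self-dual representations, with multiplicity at most one over the endomorphism algebra. We make no assumption on the rank, the torsion, the residual Galois representations or the Tate–Shafarevich group.

## 1. Introduction

Let $A$ be an abelian variety over a number field $k$, and let $G$ be a nontrivial finite group. Is there a Galois extension of $k$ with group $G$ in which $A$ acquires no new points?

### Previous results

- Mazur and Rubin [MR2], with an appendix by Larsen, treat cyclic groups of order $\ell^n$ for $\ell$ in a set of primes of positive density depending on $A$. They assume that $A$ is simple, with all endomorphisms defined over $k$. They have a similar result for curves.
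- Smith [Sm1] determines the distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families under hypotheses on the Galois module. In [Sm2] he treats the quadratic twists of every elliptic curve over $\mathbb Q$. For an arbitrary abelian variety, [Sm1] shows that the average rank of the quadratic twists is bounded.
- Fischer and Nordentoft [FN], building on [KN], treat modular $A/\mathbb Q$ of analytic rank zero and abelian $G$ whose order has only large prime factors. They allow all abelian $G$ for certain elliptic curves and products of two curves.
- Pathak and Ray [PR] treat $\ell$-groups, $\ell\ge5$, for elliptic curves over $\mathbb Q$ with trivial $\ell$-Selmer group and surjective mod $\ell$ representation. They also treat some metabelian groups.
- Keliher [Ke] treats $S_4$- and $A_4$-quartic fields, assuming $\mathrm{Sel}_2(E/\mathbb Q)=0$, a surjective mod 2 representation, and conditions on the cubic resolvent. Keliher and Park [KP] study $S_3$-extensions.

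### New results

In Theorems A and B, $A/k$ is arbitrary and $S$ is any finite set of places of $k$.

**Theorem A.** *If $G$ has odd order, there are infinitely many $G$-extensions $L/k$, split completely at $S$, with $A(L)=A(k)$. The same holds with $A$ replaced by any smooth projective geometrically connected curve of positive genus.*

In particular, the theorem of Mazur and Rubin holds for every odd prime and every abelian variety.

**Theorem B.** *Let $G$ be solvable and put $D=\mathrm{End}_k(A)\otimes\mathbb Q$. There are infinitely many $G$-extensions $L/k$, split completely at $S$, with the following properties.*

1. *The group $A(L)/A(k)$ is torsion-free. Its complexification is a multiplicity-free $D\otimes\mathbb C[G]$-module in which only self-dual irreducible representations of $G$ occur.*
2. *If $D=\mathbb Q$, only orthogonal representations occur, each at most once.*
3. *If the centre of $D$ is a product of CM fields, then $A(L)=A(k)$.*

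We prove these bounds for Selmer groups (Proposition 8.2). For example, every abelian variety with $\mathrm{End}_k(A)=\mathbb Z$ has infinitely many quadratic twists of $2^\infty$-Selmer corank at most one. The parity conjecture predicts that multiplicity one cannot always be avoided, because there are elliptic curves all of whose quadratic twists have root number $-1$ [DD1].

Both theorems come from a statement about arbitrary Galois representations. Fix a prime $p$, possibly $2$, and decomposition groups $G_w\subset G_k$. Suppose that $S$ contains the places above $p\infty$. Let $\phi_0:G_k\to\mathcal G$ be a continuous surjection onto a profinite group, unramified almost everywhere. Let $P$ be a finite normal $p$-subgroup of $\mathcal G$ such that the $p$-adic cyclotomic character factors through $\mathcal G/P$. Put
$$\mathcal X(\phi_0,P)=\{\phi:G_k\twoheadrightarrow\mathcal G\ :\ \phi\equiv\phi_0 \bmod P,\quad \phi|_{G_w}=\phi_0|_{G_w}\ (w\in S)\}.$$

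Let $X$ be a continuous finite-dimensional representation of $\mathcal G$ over a finite extension of $\mathbb Q_p$. *Local conditions* for $X$ are arbitrary subspaces of $H^1(G_w,X)$ for $w\in S$, together with the unramified subspaces elsewhere. They define $\mathrm{Sel}_\phi(X)\subset H^1(G_k,X\circ\phi)$. We give $X^*=X^\vee(1)$ the orthogonal conditions. We call $X$ *symplectic* if there is an alternating equivariant isomorphism $X\to X^*$.

**Theorem C.** *Consider finitely many absolutely irreducible $X$ with local conditions, each nontrivial on $P$. There is one $\phi\in\mathcal X(\phi_0,P)$ such that each $X$ satisfies one of the following:*

- *$\mathrm{Sel}_\phi(X)=0$ or $\mathrm{Sel}_\phi(X^*)=0$;*
- *$X$ is symplectic and both Selmer groups have dimension one.*

For quartic fields, this removes the hypotheses from the rank bound in [Ke].

**Corollary D.** *Let $E/\mathbb Q$ be any elliptic curve and $K_3$ any cubic field. Let $\delta\in\{0,1\}$ be the parity of the $2^\infty$-Selmer corank of $E/K_3$. Infinitely many quartic fields $K_4$ with cubic resolvent $K_3$ satisfy*
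$$\mathrm{rk}\,E(K_4)-\mathrm{rk}\,E(\mathbb Q)\le\delta .$$
*If $E$ has multiplicative reduction at a prime that is unramified in $K_3$ with residue degrees $1$ and $2$, then $\delta$ can be replaced by $0$.*

Our results assert existence. Unlike several of the works above, they do not count fields by discriminant.

### Method

We choose a twist whose Selmer group has minimal dimension. Minimality forces Selmer classes to persist over large Boolean cubes of further twists. We then add primes whose Frobenius elements are long commutators. Reciprocity for the Brauer group shows that this persistence is impossible unless the classes are isotropic.

Changing Selmer groups by auxiliary primes is the method of Mazur and Rubin [MR1]. The use of cubes of twists, of divisibility of iterated differences of cocycles, and of iterated commutators follows ideas of Smith [Sm1]. The ring in §7 is analogous to the rings of horizontal measures in [KN]. Choosing primes by pigeonhole and removing obstructions by a Chevalley–Warning argument come from the proof of Shafarevich's theorem [SW].

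## 2. The main technical statement

Let $\zeta$ be a primitive $p$-th root of unity. Put $\mathcal O=\mathbb Z_p[\zeta]$ and $\pi=\zeta-1$. Let $P'\subset P$ be normal in $\mathcal G$, with $Z=P/P'$ a minimal normal subgroup of $\mathcal G/P'$. Let $W$ be a representation of $\mathcal G/P'$ over $\mathbb Q_p(\zeta)$, with local conditions, such that $W^Z=0$.

**Theorem 2.1.** *Suppose that $\phi\in\mathcal X(\phi_0,P)$ minimizes $\dim\mathrm{Sel}_\phi(W)$. Let $J:W\times W\to\mathbb Q_p(\zeta)(1)$ be a symmetric equivariant bilinear form, possibly degenerate, for which the local conditions are isotropic. Then every cocycle $x$ representing a class in $\mathrm{Sel}_\phi(W)$ satisfies*
$$J(x(g),x(h))=0\qquad(g,h\in\ker\phi).$$

*Proof of Theorem C.* Enlarge the coefficient fields to a common field containing $\zeta$. Choose a series $P=P_0\supset P_1\supset\dots\supset1$ of normal subgroups of $\mathcal G$ whose factors are chief factors. Say that $X$ belongs to step $i$ if it is trivial on $P_{i+1}$ but not on $P_i$. In that case $X^{P_i}=0$.

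At step $i=0,1,\dots$, let $W$ be the sum of the $X\oplus X^*$ belonging to that step. Replace the current $\phi$ by an element of $\mathcal X(\phi,P_i)$ minimizing the Selmer dimension of $W$. This does not change the representations belonging to earlier steps.

Suppose $x\in\mathrm{Sel}_\phi(X)$ and $y\in\mathrm{Sel}_\phi(X^*)$ are nonzero. Since $P_i$ is finite and has no invariants, $H^1(\mathcal G,W)=0$. So restriction to $\ker\phi$ is injective on cohomology. The span of $(x,y)(\ker\phi)$ is therefore a subrepresentation of $X\oplus X^*$ that surjects onto both factors.

Apply Theorem 2.1 to the traces to $\mathbb Q_p(\zeta)$ of all multiples of the symmetric hyperbolic form on $X\oplus X^*$. It shows that this subrepresentation is isotropic. Hence it is the graph of an alternating isomorphism $\iota:X\to X^*$, and $y=\iota x$. By Schur's lemma $\iota$ is unique up to a scalar, so both Selmer groups have dimension one. ∎

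Sections 3–7 prove Theorem 2.1. Throughout them we fix a Selmer class violating its conclusion.

## 3. Cubes of twists

### 3.1. Fixed data

Write $W=\bigoplus W_\psi$, where $\psi$ runs over the nonzero elements of $\mathrm{Hom}(Z,\mathbb F_p)$ and $z$ acts on $W_\psi$ by $\zeta^{\psi(z)}$. The form $J$ pairs $W_\psi$ only with $W_{-\psi}$.

Fix a nontrivial $v\in Z$. Let $e$ be the projection onto the sum of the $W_\psi$ with $\psi(v)\neq0$. It is self-adjoint for $J$. Choose $\sigma\in G_k$ such that $\phi(\sigma)$ lies in $P$ and maps to $v$.

Since $\sigma-1$ is invertible on $eW$, our class has a representative $x_0$ with
$$e\,x_0(\sigma)=0 .$$
Consider all pairs consisting of such an $x_0$ and a $\mathcal G$-stable $\mathcal O$-lattice $\Lambda=\bigoplus\Lambda_\psi$ containing its values. The module $J(\Lambda,\Lambda)$ always contains a fixed nonzero element $J(x_0(g),x_0(h))$ with $g,h\in\ker\phi$. **Choose the pair for which $J(\Lambda,\Lambda)$ is minimal**, and scale $J$ so that $J(\Lambda,\Lambda)=\mathcal O(1)$.

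Put $\Lambda_m=\Lambda/\pi^m\Lambda$. For $z\in Z$ put $\lambda(z)=(z-1)/\pi\in\mathrm{End}(\Lambda)$. Modulo $\pi$, it acts on the $\psi$-component as $\psi(z)$.

Let $K/k$ be the Galois extension cut out by $\Lambda_1$, by $\mu_p$ and by the chief factors of $\mathcal G$ inside $P$. Put $\Gamma=\mathrm{Gal}(K/k)$. Then $\sigma\in G_K$, and $\sigma$ fixes $\mu_{p^\infty}$. Choose a finite set $\Sigma\supset S$ containing the ramified places of $\phi$, such that the $\Sigma$-integers of $K$ form a principal ideal domain. Let $\Pi_Q$ be the Galois group of the maximal extension of $k$ unramified outside $\Sigma\cup Q$, and put $\Pi=\Pi_\emptyset$.

By Hermite's theorem we can choose a finite set $\mathcal E\subset G_k$ with these properties:

- It contains $\sigma$ and topological generators of each $G_w$, $w\in\Sigma$.
- A cocycle of $\Pi$ with values in $\Lambda_1$, or in one of the above chief factors, is determined by its restriction to $\mathcal E$.
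- No proper open subgroup of $\mathcal G$ of index at most $|P|$ contains $\phi(\mathcal E)$.

Finally, fix finite Galois extensions $\Omega_1\subset\Omega_2\subset\cdots$ of $k$, unramified outside $\Sigma$, with these properties:

- $\Omega_m$ contains the roots of unity of order $p^{m+4}|P|$, and the maximal elementary abelian $p$-extension of $K$ unramified outside $\Sigma$.
- $G_{\Omega_m}$ acts trivially on $\Lambda_{m+1}$, and $x_0\bmod\pi^m$ vanishes on it.
- $P$ embeds in $\mathcal G_m=\mathcal G/\phi(G_{\Omega_m})$.

### 3.2. Marked primes

Fix a generator of $\mathbb Z_p(1)$. A *marked prime* is a prime $q\notin\Sigma$ with a choice of decomposition group $G_q$ and of two elements in it. The first is a Frobenius element $F_q$ agreeing with $\sigma$ on $\Omega_1$. The second is an inertia element $\tau_q$ whose tame image is the fixed generator.

For a finite abelian $p$-group $C$ there are invariant maps $\mathrm{inv}_w:H^2(G_w,C(1))\to C$. On $H^2(\Pi_Q,C(1))$ their sum over $\Sigma\cup Q$ is zero. We call this *reciprocity*.

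Suppose that a 2-cocycle $f$ of $G_q$ is inflated from an abelian $p$-group, and that the product of the exponents of this group and of $C$ divides $\mathrm Nq-1$. Evaluating the relation $F_q\tau_qF_q^{-1}=\tau_q^{\mathrm Nq}$ in the corresponding central extension gives, with a suitable sign convention,
$$\mathrm{inv}_q f=f(\tau_q,F_q)-f(F_q,\tau_q).\tag{1}$$

A marked prime splits completely in $K$, and the chosen prime above it is generated by a $\Sigma$-integer. Apply Shapiro's lemma to the Kummer character of this generator. After scaling, we obtain a cocycle
$$\theta_q\in Z^1(\Pi_{\{q\}},\mathbb F_p[\Gamma]),\qquad\theta_q(\tau_q)=1 .$$
Let $\mathcal N_q$ be the closed normal subgroup of $G_k$ generated by inertia at $q$. Then $\theta_q(\mathcal N_q)=\mathbb F_p[\Gamma]$, and $\theta_r(\mathcal N_q)=0$ for $r\ne q$. For $t$ in an $\mathbb F_p[\Gamma]$-module, $\theta_qt$ denotes the cocycle $g\mapsto\theta_q(g)t$.

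Let $Q$ be a finite set of distinct marked primes. Call $q,q'\in Q$ *parallel in $Q$* if $\theta_q-\theta_{q'}$ vanishes on $\mathcal E$ and on $F_r$ for every $r\in Q$.

**Lemma 3.1.** *Let $q,q'\in Q$ satisfy $\theta_q=\theta_{q'}$ on $\mathcal E$.*

1. *If $r\in Q$ and $\theta_r(F_q)=\theta_r(F_{q'})$, then $\theta_q(F_r)=\theta_{q'}(F_r)$.*
2. *If $q,q'$ are parallel in $Q$, then $x(F_q)=x(F_{q'})$ for every finite $\mathbb F_p[\Gamma]$-module $V$ and every $x\in Z^1(\Pi_Q,V)$.*

*Proof.* Put $\theta=\theta_q-\theta_{q'}$. It vanishes on $G_w$ for $w\in\Sigma$. For $t\in\mathrm{Hom}(V,\mu_p)$, reciprocity for $\theta t\cup x$ and (1) give
$$\bigl(t,\ x(F_q)-x(F_{q'})\bigr)=\sum_{r\in Q}\bigl(\theta(F_r)t,\ x(\tau_r)\bigr).$$
This proves part 2. For part 1 take $x=\theta_r$. Then $(\theta(F_r)t,1)=0$ for all $t$, so $\theta(F_r)=0$. ∎

**Lemma 3.2.** *There is a constant $C_0$, depending only on the fixed data, with the following property. Let $Q_0$ be a finite set of primes. Let $\Omega\supset\Omega_1$ be a finite Galois extension of $k$ unramified outside $\Sigma\cup Q_0$. Let $\sigma_1,\dots,\sigma_m\in G_k$ agree with $\sigma$ on $\Omega_1$. Then for at least $m/C_0$ indices $i$ there are distinct marked primes $q_i\notin Q_0$, with $F_{q_i}=\sigma_i$ on $\Omega$, which are all parallel in the set they form.*

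*Proof.* Choose $q_1,\dots,q_m$ successively so that $F_{q_j}=\sigma_j$ on $\Omega$ and
$$\theta_{q_i}(F_{q_j})=\theta_{q_i}(F_{q_i})\qquad(i<j).$$
An element with these properties is obtained by multiplying $\sigma_j$ by suitable elements of the $\mathcal N_{q_i}$, $i<j$. Chebotarev's theorem then supplies $q_j$.

Keep a subset of at least $m/C_0$ indices on which $\theta_{q_i}|_{\mathcal E}$ and $\theta_{q_i}(F_{q_i})$ are constant. For $i<j$ in this subset, Lemma 3.1(1) with $r=q_i$ gives $\theta_{q_j}(F_{q_i})=\theta_{q_i}(F_{q_i})$. Thus all the values $\theta_{q_i}(F_{q_j})$ coincide. ∎

### 3.3. Systems

A *system of level $n$* is a finite set $Q$ of marked primes, partitioned into pairs $(q_j^+,q_j^-)_{j\in\mathcal J}$. We require that each pair be parallel in $Q$, and that every $F_q$ agree with $\sigma$ on $\Omega_n$. Put $\theta_j=\theta_{q_j^+}-\theta_{q_j^-}$. For a *vertex* $a\in\{0,1\}^{\mathcal J}$ put $a_{q_j^\pm}=\pm a_j$.

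**Lemma 3.3.** *Let $V$ be a finite $\mathbb F_p[\Gamma]$-module, let $\tilde e:V\to V$ be linear, and let $t_q\in V$ for $q\in Q$. The cocycles $x\in Z^1(\Pi_Q,V)$ with $x(\tau_q)-a_q\tilde e\,x(F_q)=t_q$ for all $q\in Q$ are exactly*
$$x=x'+\sum_j a_j\,\theta_j\,\tilde e\,x'(F_{q_j^+}),\qquad x'=x''+\sum_q\theta_qt_q,\qquad x''\in Z^1(\Pi,V).$$
*Moreover $x=x'$ on $\mathcal E$.*

*Proof.* The $\theta_j$ vanish on $\mathcal E$ and on all $F_q$. So $x'\mapsto x$ is a bijection on cocycles which preserves these values. By Lemma 3.1(2), the equations for $x$ say that $x'(\tau_q)=t_q$. ∎

Put
$$c_a=\sum_ja_j\theta_jv\in Z^1(\Pi_Q,Z),\qquad \rho_a=c_a\phi:\Pi_Q\to\mathcal G/P' .$$
Each $\rho_a$ defines an action on $\Lambda$. These actions agree modulo $\pi$, and they agree on $G_w$ for $w\in\Sigma$. On $\Lambda_{n+1}$, the elements $F_q$ and $\tau_q$ act as $v$ and $v^{a_q}$.

Let $\mathcal L_w(a)$ be the module of $\rho_a$-cocycles $G_w\to\Lambda$ whose class in $H^1(G_w,W)$ satisfies the local condition. It is saturated in the module of cochains. For $w\in\Sigma$ it is independent of $a$, and we write $\mathcal L_w$. The group $H^2(G_w,\mathcal O(1))$ is torsion-free at every place, being zero at infinite places. Hence
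$$J(x\cup y)\text{ is a coboundary for all }x,y\in\mathcal L_w(a).\tag{2}$$

For $q\in Q$ define $u_q=0,\ e,\ -v^{-1}e$ according as $a_q=0,1,-1$. Then $u_q\equiv a_qe\bmod\pi$. Every $x\in\mathcal L_q(a)$ satisfies
$$x(\tau_q)=u_q\,x(F_q)\tag{3}$$
modulo $\pi^n$. Indeed, $x(\tau_q)$ vanishes in the summand on which inertia acts trivially. If $a_q\neq0$, then $ex$ is the coboundary of an element of $\pi^{-1}e\Lambda$, and $u_q=(v^{a_q}-1)/(v-1)$ on $eW$.

Let $\mathcal S_a$ be the module of $\rho_a$-cocycles $\Pi_Q\to\Lambda$ lying in $\mathcal L_w(a)$ for all $w\in\Sigma\cup Q$. For $m\le n$, let $\mathcal S_a(m)$ be the module of $\rho_a$-cocycles $\Pi_Q\to\Lambda_m$ that lie in the image of $\mathcal L_w$ for $w\in\Sigma$ and satisfy (3) for $q\in Q$. Reduction maps $\mathcal S_a$ to $\mathcal S_a(m)$. Lemma 3.3 and induction on $m$ give the following uniqueness statement.

**(U)** *A $\rho_a$-cocycle $\Pi_Q\to\Lambda_m$ that satisfies (3) for all $q\in Q$ and vanishes on $\mathcal E$ is zero.*

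## 4. Polynomial dependence on the twist

We identify vertices with subsets. A function $f$ from a cube to an abelian group has a unique expansion
$$f(a)=\sum_{T\subset a}\partial_Tf,\qquad\partial_Tf=\sum_{T'\subset T}(-1)^{|T\setminus T'|}f(T').$$
Its *degree* is the largest $|T|$ with $\partial_Tf\neq0$. A map to a finite set has degree at most $D$ if the $\mathbb F_p$-valued indicator function of each fibre does. We use two facts.

**(P1)** A map of degree at most $D$ that is constant on the vertices with $|a|\le D$ is constant.

**(P2)** Suppose the degrees of some maps to finite sets add up to less than the number of variables. Then there is a vertex $a\ne0$ at which they all take the same values as at $0$.

The first is immediate. For the second, the product of the relevant indicator functions would otherwise equal $\prod_j(1-a_j)$, whose degree is too large.

Let $Q$ be a system of level $n\ge m$. Define an endomorphism of $\tilde P=\Lambda_m\rtimes P$ by $\tilde e(x,g)=(ex,g)$. An *admissible lift of level $m$ at $a$* is a homomorphism $f:\Pi_Q\to\Lambda_m\rtimes\mathcal G_m$ that induces $\rho_a$ in $\mathcal G_m/P'$ and satisfies
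$$f(\tau_q)=\tilde e(f(F_q))^{a_q}\qquad(q\in Q).\tag{4}$$
Here $f(F_q)\in\tilde P$, since its image in $\mathcal G_m/P'$ is $v$.

The conditions on the two coordinates of $f$ are independent. The condition on the first coordinate is that it be a $\rho_a$-cocycle satisfying (3). Admissible lifts are unaffected by adding or removing pairs with $a_j=0$.

The *state* $\mathrm{st}_m(a)$ is the list, for $i\le m$, of the sets of restrictions to $\mathcal E$ of admissible lifts of level $i$ at $a$.

**Proposition 4.1.** *An admissible lift at $a$ is determined by its restriction to $\mathcal E$. There is a number $D(m)$, independent of the system and of its level $n\ge m$, which bounds the degrees of the following maps:*

- *the map $\mathrm{st}_m$;*
- *for each $g\in\Pi_Q$ and each prescribed restriction to $\mathcal E$, the map sending $a$ to the value at $g$ of the corresponding admissible lift of level $m$, or to $*$ if there is none.*

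*Proof.* "Bounded" means bounded in terms of $m$ and the fixed data. Bounded degree is preserved by linear combinations of any length, and by multiplication by one variable. It is also preserved by applying any function to boundedly many maps whose targets have bounded size.

Filter the kernel $\Lambda_m\times P'$ first by a chief series in $P'$ and then by the $\pi^i\Lambda_m$. The filtration is stable under $\tilde e$. Each factor $V$ is an $\mathbb F_p[\Gamma]$-module centralized by $\tilde P$. We prove the assertions for the successive quotients of $\Lambda_m\rtimes\mathcal G_m$. They hold for $\mathcal G_m/P'$, because $c_a$ is linear in $a$.

Consider one step, with kernel $V$. Let $f_a$ be the lift at the previous step with the prescribed restriction. Let $z_a\in Z^2(\Pi_Q,V)$ be the pullback under $f_a$ of a fixed extension cocycle, and put $z_a=0$ if $f_a$ does not exist. Then $a\mapsto z_a$ has bounded degree.

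The class of $z_a$ vanishes at each $q\in Q$. To see this, lift $f_a(F_q)$ to an element $y$. It commutes with $\tilde e(y)$, since $v$ acts trivially on $(1-e)\Lambda$. The exponent of $\tilde P$ divides $\mathrm Nq-1$. So $F_q\mapsto y$, $\tau_q\mapsto\tilde e(y)^{a_q}$ defines a local lift.

The kernel of $H^2(\Pi_Q,V)\to\bigoplus_{q\in Q}H^2(G_q,V)$ has bounded size. Indeed, the subgroup of classes that also vanish on $\Sigma$ has bounded index in it. By Poitou–Tate duality [NSW, §8.6], this subgroup is dual to the group of classes in $H^1(\Pi_Q,V^*)$ that vanish on $\Sigma\cup Q$. Those classes lie in the fixed finite group $H^1(\Pi,V^*)$. Consequently the indicator function of $[z_a]=0$ has bounded degree.

Choose a linear map from 2-cochains to 1-cochains that is a section of the differential on coboundaries. Applying it to $z_a$ gives a lift $f'_a$ of $f_a$ whenever $[z_a]=0$. The values of $f'_a$ have bounded degree. Hence so do the defects
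$$t_q=f'_a(\tau_q)\,\tilde e(f'_a(F_q))^{-a_q}\in V.$$

All other lifts have the form $xf'_a$ with $x\in Z^1(\Pi_Q,V)$. Such a lift satisfies (4) exactly when $x(\tau_q)-a_q\tilde e\,x(F_q)=-t_q$ for all $q$. Lemma 3.3 lists the solutions. There are boundedly many, their values have bounded degree, and their restrictions to $\mathcal E$ are distinct. Selecting the one with the prescribed restriction, if there is one, preserves bounded degree. This completes the induction.

Finally, $\mathrm{st}_m$ is a function of boundedly many of these maps. ∎

Suppose $\mathrm{st}_n(a)=\mathrm{st}_n(0)$. We then write $\hat x_a\in\mathcal S_a(n)$ for the first coordinate of the admissible lift that agrees with $(x_0,\phi)$ on $\mathcal E$.

The finite modules $\mathcal S_0(m)$ do not depend on the system, and their inverse limit is $\mathcal S_0$. So we can fix $\kappa\ge0$ such that $\mathcal S_0(\kappa+1)$ and $\mathcal S_0$ have the same image in $\mathcal S_0(1)$. The next lemma is where the minimality of $\phi$ is used.

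**Lemma 4.2.** *Suppose $\mathrm{st}_{\kappa+1}(a)=\mathrm{st}_{\kappa+1}(0)$ and $\kappa<m\le n$. Then every element of $\mathcal S_a(m)$ is congruent modulo $\pi^{m-\kappa}$ to an element of $\mathcal S_a$.*

*Proof.* There is a lift of $\rho_a$ to $\mathcal G_1$ agreeing with $\phi$ on $\mathcal E$. Together with $\phi\bmod P$, it defines a homomorphism $\phi_a$ to
$$\mathcal G=\mathcal G_1\times_{\mathcal G_1/P}\mathcal G/P .$$
This homomorphism lifts $\rho_a$. By the choice of $\mathcal E$, it lies in $\mathcal X(\phi_0,P)$. Minimality therefore gives
$$\mathrm{rank}\,\mathcal S_a=\dim\mathrm{Sel}_{\phi_a}(W)+\dim W\ \ge\ \mathrm{rank}\,\mathcal S_0 .$$

The conditions at $\Sigma$ are detected on $\mathcal E$. So equality of states and (U) show that the image of $\mathcal S_a(\kappa+1)$ in $\mathcal S_a(1)$ has dimension $\mathrm{rank}\,\mathcal S_0$. This image contains $\mathcal S_a/\pi\mathcal S_a$, and hence equals it.

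Given an element of $\mathcal S_a(m)$, we can thus subtract an element of $\mathcal S_a$ and divide by $\pi$. By saturation, the result lies in $\mathcal S_a(m-1)$. Repeat this $m-\kappa$ times. ∎

## 5. The first set of primes

Put $j_0=(p-1)\dim_{\mathbb F_p}Z$. Fix an integer $l\equiv2\pmod{p-1}$ with $l>D(\kappa+1)+j_0+\kappa+10$. Put
$$N=l+j_0+\kappa+3,\qquad n=4l+\kappa .$$
Note that $N<2l-4$. From now on all systems have level $n$. Let $B$ be a large integer. Implied constants will not depend on $B$.

**Lemma 5.1.** *There is a power $p^s$ with the following property. There are systems $Q_1$ consisting of any prescribed number of blocks of $p^s$ pairs such that, for vertices $a$ that are constant on each block:*

1. *$\mathrm{st}_n(a)=\mathrm{st}_n(0)$;*
2. *for $q$ in block $i$, the restriction $\hat x_a|_{G_q}$ depends only on the value $a_i$ of $a$ on that block.*

*Proof.* Lemma 3.2, with all $\sigma_i=\sigma$, gives arbitrarily large systems. Order their pairs. Consider the indicator function of condition 1. For each pair $j$, consider also the indicator functions of the possible values at $F_{q_j^\pm}$ of the lift defining $\hat x_a$. All have degree at most $D=D(n)$.

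By Ramsey's theorem, we can pass to an arbitrarily large subsystem on which two things hold. The coefficient $\partial_T$ of the first function depends only on $|T|$. The coefficients $\partial_T$ of the functions attached to $j$ depend only on the order type of $(j,T)$.

Take $p^s>D$ and use consecutive intervals of length $p^s$ as blocks. Fix one of the functions and a block. If the function is attached to $j$, assume that the block does not contain $j$. Group the sets $T$ that meet the block by their part outside it and by the size $t$ of their part inside it. On block-constant vertices, each group contributes a multiple of $\binom{p^s}{t}$, which is zero in $\mathbb F_p$ for $1\le t\le D$. So the function does not depend on that block. Together with (3), this proves both assertions. ∎

From now on $a$ denotes a set of blocks. By Lemma 4.2, choose $x_a\in\mathcal S_a$ congruent to $\hat x_a$ modulo $\pi^{4l}$. At $a=0$ take the original $x_0$.

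**Lemma 5.2.** *Let $Q_1\cup Q_2$ be a system, where $Q_2$ may be empty, and fix a vertex $b$ for $Q_2$. Let $T$ be a set of at most $4l$ blocks. For each $a\subset T$, let $y_a\in\mathcal S_{a,b}$ be congruent to $x_a$ modulo $\pi^{4l}$ on $\mathcal E$ and on all $G_q$, $q\in Q_1$. Then $\partial_Ty\equiv0\bmod\pi^{|T|}$.*

*Proof.* We use induction on $|T|$, and may assume $T\ne\emptyset$. Let $d_a$ be the cochain differential for $\rho_{a,b}$. Let $c_i$ be the twisting cocycle of block $i$. Then
$$\rho_{a,b}(g)=\prod_i\bigl(1+\pi a_i\lambda(c_i(g))\bigr)\rho_{0,b}(g).\tag{5}$$
So every $t$-fold difference of $a\mapsto d_a$ is divisible by $\pi^t$. Apply the Leibniz rule for $\partial_T$ to $d_ay_a=0$. By the inductive hypothesis, $d_T(\partial_Ty)\equiv0\bmod\pi^{|T|}$.

Modulo $\pi^{|T|}$, the cocycle $\partial_Ty$ vanishes on $\mathcal E$. It satisfies (3) at $Q_2$, because there $u_q$ is independent of $a$. At a prime $q$ of block $i$ it vanishes on $G_q$ unless $T=\{i\}$. In that case it satisfies (3), because $x_0(\tau_q)=0$ and $ex_0(F_q)\equiv ex_0(\sigma)=0$. Now apply (U) at the vertex $(T,b)$. ∎

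In particular, the cochains $x^T=\pi^{-|T|}\partial_Tx$ are integral for $|T|\le4l$.

Let $\mathcal N_i$ be the product of the $\mathcal N_q$ over the primes of block $i$. Since $Z$ is irreducible, $c_i(\mathcal N_i)=Z$. An element $t\in\mathcal N_i$ acts under $\rho_a$ as $c_i(t)^{a_i}$, and $x_a(t)=0$ if $a_i=0$. If the actions of $g$ and $h$ commute, any cocycle $f$ satisfies
$$f([g,h])=(g-1)f(h)-(h-1)f(g).$$

Let $T=\{i_1,\dots,i_m\}$ with $2\le m\le4l$. Take $t_r\in\mathcal N_{i_r}$, and put $z_r=c_{i_r}(t_r)$ and
$$g=[t_m,[\dots,[t_3,[t_1,t_2]]\dots]].$$
Then $g$ lies in every $\mathcal N_{i_r}$ and acts trivially under every $\rho_a$. Hence $x^{T'}(g)=0$ unless $T'\supset T$. The commutator formula gives
$$x^T(g)\equiv\lambda(z_m)\cdots\lambda(z_3)\Bigl(\lambda(z_1)x^{\{i_2\}}(t_2)-\lambda(z_2)x^{\{i_1\}}(t_1)\Bigr)\pmod\pi.\tag{6}$$

For distinct blocks $i,j$, let $Y_{ij}\subset\Lambda_1$ be the span of the $x^{\{i,j\}}([t,t'])$ with $t\in\mathcal N_i$ and $t'\in\mathcal N_j$. Conjugating $t$ and $t'$ shows that $Y_{ij}$ is $\mathcal G$-stable. Let $\tilde Y_{ij}$ be the sum of its projections to the $\psi$-components.

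**Lemma 5.3.** *The form $J\bmod\pi$ is not identically zero on $\tilde Y_{ij}$.*

*Proof.* Work in $\Lambda_1/\tilde Y_{ij}$, and write $f=x^{\{i\}}$ and $c=c_i$. For each $\psi$, apply (6) with a fixed $t'\in\mathcal N_j$ such that $\psi(c_j(t'))=1$. This yields an element $m$ with
$$f(t)=\lambda(c(t))\,m\qquad(t\in\mathcal N_i).$$
The cocycle relation for $x_{\{i\}}=x_0+\pi f$ gives
$$f(gh)=f(g)+gf(h)+\lambda(c(g))\,g\,x_0(h).$$
Apply it to both sides of $gt=(gtg^{-1})g$, for $t\in\mathcal N_i$. We obtain $\lambda(z)\bigl(x_0(g)-gm+m\bigr)=0$ for all $z\in Z$. Hence $x_0(g)=gm-m$.

It follows that $g\mapsto f(g)-\lambda(c(g))gm$ is a cocycle. It vanishes on $\mathcal N_i$, so it factors through $\Pi$, and hence through $\mathrm{Gal}(\Omega_1/k)$. It vanishes at $\sigma\in\mathcal E$, so it vanishes at $F_q$ for $q$ in block $i$. Thus $f(F_q)=0$. By (3), $f(\tau_q)=u_qf(F_q)=0$. Therefore $\lambda(v)m=0$, that is, $em=0$.

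Lift $m$ to $(1-e)\Lambda$ and subtract its coboundary from $x_0$. The new representative still satisfies $ex_0(\sigma)=0$. Its values lie in the preimage $\Lambda'$ of $\tilde Y_{ij}$ in $\Lambda$. By the minimal choice in §3.1, $J(\Lambda',\Lambda')=\mathcal O(1)$. ∎

Take $Q_1$ with $2B+O(1)$ blocks. By pigeonhole, two disjoint pairs of blocks have the same $Y$, say $Y_{12}=Y_{34}$. Keep these four blocks and two further disjoint sets $\mathcal I_1,\mathcal I_2$ of $B$ blocks each. Then $|Q_1|=O(B)$.

By Lemma 5.3, there are generators $\eta_1=x^{\{1,2\}}([t_1,t_2])$ and $\eta_2=x^{\{3,4\}}([t_3,t_4])$, and a character $\psi$, with $J(\eta_{1,\psi},\eta_{2,-\psi})\not\equiv0$. Since $Y_{12}$ is $\mathcal G$-stable and $Z$ is irreducible, we may assume that $\psi(v)\ne0$. Modulo $\pi$, the projection to each component is a linear combination of products of at most $j_0$ operators $\lambda(z)$. So there are $z_1,\dots,z_j\in Z$, with $0\le j\le j_0$, such that
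$$\gamma:=J\bigl(e\eta_1,\ \lambda(z_1)\cdots\lambda(z_j)\eta_2\bigr)\not\equiv0\pmod\pi .$$

A *label* is a pair $(U_1,U_2)$ of sets of blocks. Here $U_1$ consists of $1,2$ and $l-2$ blocks from $\mathcal I_1$, while $U_2$ consists of $3,4$ and $l-2+j$ blocks from $\mathcal I_2$. There are $\gg B^{2l-4}$ labels. We have $\lambda(v)^{l-2}\equiv e$. So (6) provides iterated commutators $g_{U_1},g_{U_2}$ such that
$$x^T(g_{U_i})=0\ \text{ unless }T\supset U_i,\qquad J\bigl(e\,x^{U_1}(g_{U_1}),\,x^{U_2}(g_{U_2})\bigr)\equiv\gamma\pmod\pi.\tag{7}$$

## 6. The second set of primes

Let $\Omega\supset\Omega_n$ be a finite Galois extension of $k$, unramified outside $\Sigma\cup Q_1$. Take it large enough that all $\theta_r$ with $r\in Q_1$, and all $x_a\bmod\pi^{4l}$, factor through its Galois group. Apply Lemma 3.2 to the elements $g_{U_1}g_{U_2}\sigma$. We obtain a set $Q_2$ of $\gg B^{2l-4}$ marked primes with distinct labels. Discard one if necessary, and pair them arbitrarily.

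For $r\in Q_1$ and $q\in Q_2$ we have $\theta_r(F_q)=\theta_r(\sigma)$, because the $g_{U_i}$ are commutators in $G_K$. So the pairs of $Q_1$ remain parallel in $Q=Q_1\cup Q_2$. By Lemma 3.1(1), any two primes of $Q_2$ are also parallel in $Q$. Thus $Q$ is a system. If $q$ has label $(U_1,U_2)$, then
$$e\,x_a(F_q)\equiv e\,x_a(g_{U_1})+e\,x_a(g_{U_2})\pmod{\pi^{4l}}.\tag{8}$$

We seek a vertex $b$ for $Q_2$ that satisfies the following conditions, for every set $a$ of fewer than $N$ blocks:

- **(a)** $\mathrm{st}_n(a,b)=\mathrm{st}_n(0)$;
- **(b)** $\hat x_{a,b}(F_q)=\hat x_a(F_q)$ for all $q\in Q_1$;
- **(c)** $\sum_{q\in Q_2}b_q\,x^{a}(F_q)\equiv0\pmod\pi$.

These are $O(B^N)$ conditions of bounded degree, and $b=0$ satisfies them. There are $\gg B^{2l-4}$ variables, and $N<2l-4$. So for large $B$, (P2) gives a solution $b\neq0$. Fix one. Since $D(\kappa+1)<N$, (P1) shows that
$$\mathrm{st}_{\kappa+1}(a,b)=\mathrm{st}_{\kappa+1}(0)\quad\text{for every set of blocks }a.\tag{9}$$

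For $|a|<N$, choose $y_a\in\mathcal S_{a,b}$ congruent to $\hat x_{a,b}$ modulo $\pi^{4l}$. By (b) and Lemma 5.2, the cochains $y^T=\pi^{-|T|}\partial_Ty$ are integral for $|T|<N$.

Finally, fix $q^*\in Q_2$ with $b_{q^*}\ne0$. Let $(U_1,U_2)$ be its label, and put $U=U_1\cup U_2$. Then $2l\le|U|\le2l+j_0$.

## 7. The contradiction

### 7.1. Cochains over the cube $U$

Let $R$ be the $\mathcal O$-algebra of functions on $\{0,1\}^U$ with basis $\varepsilon_T=\prod_{i\in T}\pi a_i$, for $T\subset U$. We have
$$\varepsilon_T\varepsilon_{T'}=\pi^{|T\cap T'|}\varepsilon_{T\cup T'}.$$
Put $M=\Lambda\otimes_{\mathcal O}R$, and write $m^T$ for the coefficients of $m\in M$. By (5), the families $\rho_{a,0}$ and $\rho_{a,b}$ define actions $\rho$ and $\rho'$ on $M$. They are congruent modulo $\pi$. Let $d$ and $d'$ be their differentials.

Let $\langle m,m'\rangle\in\mathcal O(1)$ be the coefficient of $\varepsilon_U$ in $J(m,m')$. Thus
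$$\pi^{|U|}\langle m,m'\rangle=\sum_{a\subset U}(-1)^{|U\setminus a|}J(m|_a,m'|_a).\tag{10}$$
This form is symmetric and equivariant for both actions. Cup products of $M$-valued cochains are taken with this form. We write $\cup$ for the action $\rho$ and $\cup'$ for the action $\rho'$.

Put $M_i=\varepsilon_{U_i}M$ for $i=1,2$. Put $M_3=\bigoplus_{|T|\ge N}\varepsilon_T\Lambda$ and $M^+=M_1+M_2+M_3$. These submodules are stable under both actions. The multiplication rule, together with $N+l\ge|U|+3$, gives
$$\langle M_1,M_1\rangle\equiv\langle M_2,M_2\rangle\equiv\langle M_3,M^+\rangle\equiv0\pmod{\pi^3}.\tag{11}$$
It also gives, for $m_i\in M_i$,
$$\begin{aligned}&\langle m_1,m_2\rangle\equiv J(m_1^{U_1},m_2^{U_2})\pmod\pi,\\&\langle m_1,m_2\rangle\equiv0\pmod{\pi^2}\quad\text{if }m_1^{U_1}\equiv m_2^{U_2}\equiv0\pmod\pi.\end{aligned}\tag{12}$$

Define $M$-valued 1-cochains of $\Pi_Q$ by
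$$x=\sum_{T\subset U}\varepsilon_Tx^T,\qquad y=\sum_{T\subset U,\ |T|<N}\varepsilon_Ty^T,\qquad\xi=y-x .$$
They have the following properties.

**(F1)** We have $dx=0$. The cochain $d'y$ takes values in $M_3$, because it vanishes at every vertex with $|a|<N$.

**(F2)** We have $\xi\equiv0\bmod\pi^3$ on $\mathcal E$ and on $G_q$ for $q\in Q_1$. This follows from (b) and Lemma 5.1.

**(F3)** For $w\in\Sigma$, both actions of $G_w$ are the original action on each coefficient. All coefficients of $x$ and $y$ restrict to elements of $\mathcal L_w$.

**(F4)** For $q\in Q_2$, the actions of $G_q$ are independent of $a$, so $y|_{G_q}$ is a $\rho'$-cocycle. Modulo $\pi^3$,
$$x(\tau_q)=0,\qquad y(\tau_q)=u_qy(F_q),\qquad e\,x(F_q)\in M_1+M_2 .$$
The last assertion follows from (7) and (8): for any label $(U_1',U_2')$, the inclusion $U'_i\subset U$ forces $U'_i=U_i$.

**Lemma 7.1.** *The cochain $\xi$ takes values in $M^++\pi M$. Its coefficients $\xi^{U_1}$ and $\xi^{U_2}$ are cocycles modulo $\pi$. Moreover, modulo $\pi$,*
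$$\sum_{q\in Q_2}b_qJ\bigl(e\,x^{U_1}(F_q),y^{U_2}(F_q)\bigr)\equiv\sum_{q\in Q_2}b_qJ\bigl(e\,y^{U_1}(F_q),x^{U_2}(F_q)\bigr)\equiv b_{q^*}\gamma.\tag{13}$$

*Proof.* Work modulo $\pi$. Then $d\xi$ takes values in $M_3$. So if $|T|<N$ and $\xi^{T'}=0$ for all $T'\subsetneq T$, the coefficient $\xi^T$ is a cocycle. Suppose in addition that $T$ contains neither $U_1$ nor $U_2$. Then (F2), (F4) and (U), applied at the vertex $(0,b)$, give $\xi^T=0$. The first two assertions follow by induction.

By Lemma 3.1(2), $\xi^{U_i}(F_q)$ is independent of $q\in Q_2$. By (c), we may therefore replace $y$ by $x$ in (13). By (7) and (8), only $q^*$ then contributes. ∎

Put $\Psi=d'y\cup'y$. This is a 3-cochain with values in $\mathcal O(1)$. It vanishes modulo $\pi^3$ on each $G_w$, $w\in\Sigma\cup Q$.

**Lemma 7.2.** *Let $s\in\{1,2\}$. If $\Theta$ is a 2-cochain of $\Pi_Q$ with $d\Theta\equiv\Psi\bmod\pi^s$, then*
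$$\sum_{w\in\Sigma\cup Q}\mathrm{inv}_w(\Theta\bmod\pi^s)=0 .$$

*Proof.* Fix $a\subset U$. On each $G_w$ with $w\in\Sigma\cup Q$, the cochain $y|_a$ is congruent modulo $\pi^{4l}$ to an element of $\mathcal L_w(a,b)$. For $w\in\Sigma\cup Q_2$, this holds because $y|_a$ is an integer combination of the $y_{a'}$. For $w\in Q_1$, it holds because $y|_a\equiv x_a$ there.

By (F1), the differential of $y|_a$ is divisible by $\pi^N$. So $y|_a$ reduces to an element of $\mathcal S_{a,b}(N)$. By (9) and Lemma 4.2, there is $y'_a\in\mathcal S_{a,b}$ with $y'_a\equiv y|_a\bmod\pi^{N-\kappa}$.

Put $\Theta_a=J(y|_a\cup y'_a)$, using the action $\rho_{a,b}$. Then
$$d\Theta_a\equiv J\bigl((d'y)|_a\cup y|_a\bigr)\pmod{\pi^{2N-\kappa}}.$$
By (2), all local invariants of $\Theta_a$ vanish modulo $\pi^{4l}$. Both $2N-\kappa$ and $4l$ are at least $|U|+2$. By (10),
$$\pi^{|U|}\Theta-\sum_{a\subset U}(-1)^{|U\setminus a|}\Theta_a$$
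is therefore a 2-cocycle of $\Pi_Q$ modulo $\pi^{|U|+s}$. Reciprocity for this cocycle proves the lemma. ∎

We now construct a cochain $\Theta$ that violates Lemma 7.2.

### 7.2. The case of odd $p$

Take $s=1$ and $\Theta=\xi\cup x$. Modulo $\pi$ we have $d\Theta=d'y\cup x=\Psi$, because $d'y\cup\xi=0$ by (11) and Lemma 7.1.

The invariants at $\Sigma$ and $Q_1$ vanish, by (F3), (2) and (F2). At $q\in Q_2$, formula (1) and (F4) give
$$\mathrm{inv}_q\Theta=b_q\langle e\,y(F_q),\,e\,x(F_q)\rangle .$$
By (11), (12) and (13), the sum of the invariants is $2b_{q^*}\gamma\neq0$. This contradicts Lemma 7.2.

### 7.3. The case $p=2$

Here $\mathcal O=\mathbb Z_2$ and $\pi=-2$. We take $s=2$, so we must work modulo 4.

We use simplicial notation for the action $\rho$. At $(g_1,g_2,g_3)$, a 1-cochain $u$ has values $u_{ij}=g_1\cdots g_i\,u(g_{i+1}\cdots g_j)$, and similarly for 2-cochains. For a 2-cocycle $z$ put $(z\circ u)_{012}=\langle z_{012},u_{02}\rangle$. Expanding the differential and using $dz=0$ gives
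$$d(z\circ u)=z\cup u-u\cup z+\langle z_{123},(du)_{013}\rangle-\langle z_{012},(du)_{023}\rangle.\tag{14}$$

The multiplication rule for the $\varepsilon_T$ shows that $\langle m,m\rangle$ is always even. Put $\mathsf q(m)=\langle m,m\rangle/2$. Write $\rho'(g)=(1-2\chi(g))\rho(g)$. Each $\chi(g)$ is a sum of projections to $\psi$-components, and $\chi$ is a cocycle modulo 2. The $\psi$-components are mutually orthogonal, since $\psi=-\psi$.

By Lemma 7.1 we can write
$$\xi=\alpha+2\beta,\qquad\alpha=\alpha_1+\alpha_2+\alpha_3 .$$
Here $\alpha_3$ consists of the terms of $\xi$ with $|T|\ge N$. For $i=1,2$, the cochain $\alpha_i$ consists of the terms with $|T|<N$ and $T\supset U_i$. The remaining terms form $2\beta$. Put
$$f=x+\alpha,\qquad z=df=d\alpha,\qquad z'_{012}=(d\beta)_{012}-\chi_{01}y_{12}.$$
Then $y=f+2\beta$ and $d'y=z+2z'$.

Both $z$ and $d'y$ take values in the direct summand $M^+$, so $z'$ does too. Also $z$ takes values in $M_3+2M$. By (11), the values of $z$ and $z'$ are orthogonal modulo 2, and $\mathsf q(\chi_{01}z_{123})$ is even.

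**A primitive of $\Psi$.** By definition,
$$\Psi\equiv z\cup f+2\bigl[z'\cup f+z\cup\beta+\langle z_{012},\chi_{02}f_{23}\rangle\bigr]\pmod4.\tag{15}$$
Put $\omega_{012}=\mathsf q(\chi_{01}f_{12})$. Modulo 2 we have
$$\begin{aligned}
d(\beta\cup f)&\equiv z'\cup f+\langle\chi_{01}f_{12},f_{23}\rangle+\beta\cup z,\\
d(z\circ\beta)&\equiv z\cup\beta+\beta\cup z+\langle z_{123},\chi_{01}f_{13}\rangle+\langle z_{012},\chi_{02}f_{23}\rangle,\\
d\omega&\equiv\langle\chi_{01}f_{12},f_{23}\rangle+\langle z_{123},\chi_{01}f_{13}\rangle .
\end{aligned}$$
The first line is the Leibniz rule, and the second is (14). For the third, the cocycle relation for $\chi$ gives
$$d\omega\equiv\mathsf q(\chi_{01}f_{23})+\mathsf q(\chi_{01}f_{13})+\mathsf q(\chi_{01}f_{12}),$$
and one then applies $\mathsf q(\chi_{01}\,\cdot\,)$ to $f_{12}+f_{23}=f_{13}+z_{123}$. The three lines add up to the bracket in (15).

Next, by (11),
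$$z\cup f\equiv d(\alpha\cup x)+d\alpha_1\cup\alpha_2+d\alpha_2\cup\alpha_1\pmod4 .$$
By Lemma 7.1, the coefficient $(d\alpha_i)^{U_i}$ is even. So by (12), $\alpha_1\cup d\alpha_2$ is even, and the values of $d\alpha_1$ and $d\alpha_2$ are orthogonal modulo 4. Now (14) gives
$$d\alpha_1\cup\alpha_2+d\alpha_2\cup\alpha_1\equiv d\bigl(\alpha_1\cup\alpha_2+d\alpha_2\circ\alpha_1\bigr)\pmod4 .$$
Hence $d\Theta\equiv\Psi\bmod4$ for
$$\Theta=\xi\cup x+\alpha_1\cup\alpha_2+d\alpha_2\circ\alpha_1+2\,\beta\cup\alpha+2\,z\circ\beta+2\omega .$$

**The local invariants.** At $w\in\Sigma$ we have $\chi=0$. The coefficients of $x$, of the $\alpha_i$ and of $\beta$ all lie in the saturated module $\mathcal L_w$. So $\mathrm{inv}_w\Theta=0$ by (2).

At $q\in Q_1$ we have $\chi=0$ and $\xi\equiv0\bmod8$, so $\Theta\equiv0\bmod4$.

At $q\in Q_2$ we use (1), writing $F=F_q$ and $\tau=\tau_q$. The cochains are unramified on $(1-e)M$, and on all of $M$ if $b_q=0$. These parts contribute zero.

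Suppose $b_q\ne0$, and project to $eM$. Modulo 8 we have $\rho(F)=-1$, $\rho(\tau)=1$, $\chi(F)=0$ and $\chi(\tau)=1$. Decompose by monomials as before:
$$m=e\,x(F)=m_1+m_2+m_3,\qquad m'=e\,y(F)=m_1'+m_2'+2t,\qquad m_3'=0 .$$
By (F4), the cochains take the following values modulo 4.

| | $F$ | $\tau$ | $F\tau$ and $\tau F$ |
|---|---|---|---|
| $x$ | $m$ | $0$ | $m$ |
| $y$ | $m'$ | $m'$ | $0$ |
| $\alpha_i$ | $m_i'-m_i$ | $m_i'$ | $-m_i$ |
| $\beta$ | $t$ | $t$ | $0$ |

The six terms of $\Theta$ contribute to $\Theta(\tau,F)-\Theta(F,\tau)$ as follows, modulo 4.

| Term | Contribution |
|---|---|
| $\xi\cup x$ | $\langle m_1',m_2\rangle+\langle m_1,m_2'\rangle+2\langle t,m\rangle$ |
| $\alpha_1\cup\alpha_2$ | $2\langle m_1',m_2'\rangle-\langle m_1',m_2\rangle-\langle m_1,m_2'\rangle$ |
| $d\alpha_2\circ\alpha_1$ | $-2\langle m_1,m_2'\rangle$ |
| $2\,\beta\cup\alpha$ | $2\langle t,m\rangle$ |
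| $2\,z\circ\beta$ | $0$ |
| $2\omega$ | $2\langle m_1',m_2'\rangle$ |

Therefore
$$\mathrm{inv}_q\Theta\equiv2\langle m_1,m_2'\rangle\equiv2J\bigl(e\,x^{U_1}(F_q),y^{U_2}(F_q)\bigr)\pmod4 .$$
By (13), the sum of the invariants is $2\gamma\not\equiv0\bmod4$. This contradicts Lemma 7.2, and completes the proofs of Theorem 2.1 and Theorem C. ∎

## 8. Abelian varieties

We use Shafarevich's theorem in the following form [NSW, §9.6], [SW]. *If a finite group $H$ acts on a finite nilpotent group $P$, then every surjection $G_k\to H$ lifts to a surjection $G_k\to P\rtimes H$.* We first add splitting conditions.

**Lemma 8.1.** *If $P$ is a $p$-group and the surjection $G_k\to H$ is trivial on $G_w$ for all $w\in S$, then the lift can be chosen trivial on these groups.*

*Proof.* Let $\mathcal F$ be the $p$-group of functions $P^m\to P$ generated by the coordinate functions and their $H$-translates. Choose a surjective lift $G_k\to\mathcal F\rtimes H$. Topological generators of the $G_w$, $w\in S$, map to elements $f_1,\dots,f_t\in\mathcal F$, where $t$ is independent of $m$. It suffices to find $y\in P^m$ whose coordinates generate $P$ and for which all $f_i(y)=1$. We then compose with evaluation at $y$.

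Start at $y=(1,\dots,1)$, and reserve a long block of coordinates for each $g\in P$. Treat the blocks in turn, replacing the coordinates in the block of $g$ by $g^{a_j}$ with $a_j\in\{0,1\}$.

In $\mathbb F_p[P]$, the element $f_i(y)$ is a product of constants and of factors $1+a_j(g'-1)$. The $|P|$-th power of the augmentation ideal is zero, so $f_i(y)$ has degree less than $|P|$ in $a$. By (P2), some nonzero $a$ preserves all the equations $f_i(y)=1$. ∎

We also use a consequence of the theorems of Hermite and Chebotarev.

**(H)** Given a finite set of places $S_0$ and an integer $t$, we can enlarge $S$ so that no nontrivial extension of $k$ of degree at most $t$, unramified outside $S_0$, splits completely at $S$.

Write $H^1_f$ for the Selmer group defined by the Kummer conditions above $p$ and the unramified conditions elsewhere.

**Proposition 8.2.** *Let $G$ be solvable. There is a $G$-extension $L/k$, split completely at $S$ and linearly disjoint from $k(A[p^\infty])$ for all $p$ dividing $|G|$, with the following property. For each nontrivial irreducible $\overline{\mathbb Q}$-representation $\varrho$ of $G$ there is a prime $p$ dividing $|G|$ such that*
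$$\dim H^1_f(k,V\otimes\varrho)\le1$$
*for every embedding $\overline{\mathbb Q}\to\overline{\mathbb Q}_p$ and every irreducible constituent $V$ of $V_pA\otimes\overline{\mathbb Q}_p$. Equality holds only if $V\otimes\varrho$ is symplectic.*

*Proof.* We use induction on $|G|$, the trivial group being clear. Enlarge $S$ to contain the places above $|G|\infty$. By (H), enlarge it further so that every Galois extension of degree at most $|G|^2$ that splits at $S$ has the stated disjointness.

The Fitting subgroup of a nontrivial solvable group is not contained in its Frattini subgroup. So $G=PH$, with $P$ a normal $p$-subgroup and $H$ a proper subgroup. Thus $G$ is a quotient of $P\rtimes H$. The required property passes to quotients, so it suffices to realize $P\rtimes H$.

Take an $H$-extension given by induction, and lift it by Lemma 8.1. Apply Theorem C to
$$\mathcal G=\mathrm{Gal}(k(A[p^\infty])/k)\times(P\rtimes H)$$
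and to all $X=V\otimes\varrho$ with $\varrho$ irreducible and nontrivial on $P$. This changes neither the $H$-extension nor the splitting at $S$. It remains to check that the Selmer groups of $X$ and $X^*$ have equal dimension.

By Faltings' theorem, $V=\iota(V_pA'\otimes\overline{\mathbb Q}_p)$ for a simple factor $A'$ of $A$ and a primitive idempotent $\iota\in D'\otimes\overline{\mathbb Q}_p$, where $D'=\mathrm{End}_k(A')\otimes\mathbb Q$. Neither $X$ nor $X^*$ has global invariants. The Greenberg–Wiles formula [NSW, §8.7] therefore shows that the difference of the two dimensions is
$$\dim\varrho\cdot\Bigl(\sum_{w\mid p}\dim H^1_f(k_w,V)-\sum_{w\mid\infty}\dim V^{G_w}\Bigr).$$
The two sums are the dimensions of the $\iota$-parts, after tensoring over $\mathbb Q$ with $\overline{\mathbb Q}_p$, of
$$\mathrm{Lie}(A')\qquad\text{and}\qquad\bigoplus_{w\mid\infty}H_1(A'(\bar k_w),\mathbb Q)^{G_w}.$$
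Both are vector spaces over the division algebra $D'$, of dimension $[k:\mathbb Q]\dim A'$ over $\mathbb Q$. Hence they are isomorphic, and the difference is zero. ∎

*Proof of Theorem B.* Take $L$ as in Proposition 8.2. By Faltings' theorem, the simple $D\otimes\overline{\mathbb Q}_p$-modules correspond to the constituents $V$. By the Kummer map, $\dim H^1_f(k,V\otimes\varrho)$ bounds the multiplicity in $A(L)\otimes\overline{\mathbb Q}_p$ of the corresponding simple module tensored with $\varrho^\vee$. The trivial representation of $G$ does not occur in $(A(L)/A(k))\otimes\mathbb C$. So this module is multiplicity-free.

If $V\otimes\varrho$ is symplectic, linear disjointness gives $V\simeq V^*$ and $\varrho\simeq\varrho^\vee$. If $D=\mathbb Q$, then $V$ is symplectic, so $\varrho$ is orthogonal. If the centre of $D$ is a product of CM fields, the Rosati involution acts on it by complex conjugation. The centre then acts on the constituents $V$ and $V^*$ through different characters, so $V\not\simeq V^*$ and the rank does not grow.

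It remains to make $A(L)/A(k)$ torsion-free. Include in $S$ two primes of good reduction with different residue characteristics. Then $A(L)_{\rm tors}$ is killed by an integer $t$ independent of $L$. Suppose that $y\in A(L)$ has a nonzero multiple in $A(k)$. Then $|G|y-\mathrm{Tr}_{L/k}\,y$ is torsion, so $t|G|y\in A(k)$. Hence $k(y)/k$ is unramified outside a fixed finite set. Enlarging $S$ in advance by (H) forces $k(y)=k$.

Finally, (H) lets us make $L$ linearly disjoint from any given finite extension. So there are infinitely many $L$. ∎

*Proof of Theorem A.* A group of odd order is solvable, by Feit–Thompson. It has no nontrivial self-dual irreducible representation, by Burnside. So the statement for $A$ follows from Theorem B(1).

For a curve $C$ of positive genus, choose a finite Galois extension $k'/k$ over which $C$ embeds in its Jacobian. Apply the result to $\mathrm{Res}_{k'/k}\mathrm{Jac}(C_{k'})$, with $L\cap k'=k$. Then $C(Lk')=C(k')$, and hence $C(L)=C(k)$. ∎

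*Proof of Corollary D.* We use the correspondence recalled in [Ke, §2]. Quartic fields $K_4$ with resolvent $K_3$ arise from quadratic extensions $F=K_3(\sqrt\alpha)$ with $\alpha$ of square norm. The three-dimensional constituent $\varrho$ of the permutation representation of $K_4$ is induced from the character of $F/K_3$.

Take $\alpha=\beta\,\mathrm N_{K_3/\mathbb Q}(\beta)$. Choose $\beta$ close to $1$ at all places above $2$, $\infty$ and the bad primes. Also fix a large auxiliary prime that splits completely in $K_3$, and require $\beta$ to have valuations $(1,0,0)$ above it. Let $S$ consist of all these rational places.

Let $\mathcal G$ be the image of $G_{\mathbb Q}$ in $\mathrm{GL}(V_2E)\times S_4$. Inertia at the auxiliary prime shows that $\mathcal G$ contains the normal Klein subgroup $P$ of $S_4$.

The representation $X=V_2E\otimes\varrho$ is absolutely irreducible. Indeed, its three $P$-isotypic parts are permuted transitively, and $V_2E$ is absolutely irreducible over $K_3$ because $\mathrm{End}_{K_3}(E)=\mathbb Z$. Also, $X$ and its Kummer conditions are self-dual.

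Theorem C now gives new fields $K_4$ and $F$, with the same resolvent and the same completions above $S$, such that
$$\mathrm{rk}\,E(K_4)-\mathrm{rk}\,E(\mathbb Q)\le\dim H^1_f(\mathbb Q,X)=r_2(E/F)-r_2(E/K_3)\le1 .$$
Here $r_2$ denotes the $2^\infty$-Selmer corank.

By [DD2], $(-1)^{r_2(E/F)}$ equals the root number of $E/F$ whenever $F$ is a quadratic extension of a number field over which $E$ is defined. All bad and infinite places split in $F/K_3$, so this root number is $+1$. Hence $\dim H^1_f(\mathbb Q,X)=\delta$.

Now suppose that $\ell$ is a multiplicative prime as in the statement and that $\delta=1$. Choose $\beta$ close to $(1,\ell)$ in $K_3\otimes\mathbb Q_\ell$ instead. The place of residue degree two then ramifies in $F$, and $E$ has split multiplicative reduction there. All other bad and infinite places still split. The root number becomes $-1$, so $\dim H^1_f(\mathbb Q,X)=0$.

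In both cases, varying the auxiliary prime gives infinitely many fields. ∎
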